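\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dmu}{\,d\mu}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent\textbf{#1:} }{\hfill$\square$\par\medskip}
\newcommand{\remk}{\par\medskip\noindent\textbf{Remark:} }

\title[Non-branching and Poincar\'e inequalities]{Non-branching and Poincar\'e inequalities for Hilbertian spaces with the measure contraction property}
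\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that geodesics do not branch in an infinitesimally Hilbertian space with the measure contraction property $MCP(K,N)$. This extends Deng's theorem for $RCD(K,N)$-spaces to a class that contains sub-Riemannian geometries and has no Bochner inequality. The result follows from a H\"older inequality for quadruples of points, whose proof uses only comparison estimates for the Laplacian and for volumes. We deduce that these spaces satisfy a local $(1,1)$-Poincar\'e inequality, which answers a question of Eriksson-Bique in the Hilbertian case. Other consequences are the existence and uniqueness of optimal transport maps, rigidity of the measure class, and the removal of the Sard hypothesis from a theorem of Borza and Rizzi. Without the Hilbertian assumption we obtain a $(1,p)$-Poincar\'e inequality for $p>N-1$.
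\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The measure contraction property is one of the weakest synthetic lower bounds for Ricci curvature. Versions of it were introduced by Ohta \cite{Ohta} and Sturm \cite{SturmII}, and we use Ohta's. It asks that any set can be contracted to any point along geodesics with a controlled loss of volume (Definition \ref{def:mcp}). Unlike the curvature-dimension condition $CD(K,N)$, it holds in the Heisenberg group \cite{Juillet}, and indeed in every Carnot group of step two \cite{BadRif}.

Much of the theory of $MCP(K,N)$-spaces rests on a second hypothesis, that geodesics do not branch, or at least that almost all of them do not. A space is \emph{non-branching} if two geodesics $[0,1]\to X$ that agree on $[0,t]$ for some $t>0$ are equal. A hypothesis of this kind underlies the known results on the $(1,1)$-Poincar\'e inequality \cite{Renesse}, optimal transport maps \cite{CavMon}, rigidity of the measure \cite{Kell} and the sharp spectral gap \cite{HanMil}. It does not follow from $MCP(K,N)$. The plane with the maximum norm branches, and Ketterer and Rajala \cite{KetRaj} used that norm to build much wilder examples.

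For $CD(K,N)$-spaces the remedy is to require the space to be \emph{infinitesimally Hilbertian}, which means that $W^{1,2}$ is a Hilbert space. This gives the class $RCD(K,N)$. Rajala and Sturm \cite{RajStu} showed that these spaces are essentially non-branching. Deng \cite{Deng}, building on work of Colding and Naber \cite{ColNab}, showed that they are non-branching, which had been open even for limits of Riemannian manifolds. The first proof uses convexity of the entropy, and the second uses Hessian estimates derived from the Bochner inequality. Neither tool exists under $MCP(K,N)$. There, Hilbertianity and essential non-branching have been imposed as separate assumptions; see \cite{BPY} for a recent instance. We show that the first implies the second.

\begin{theorem}\label{thm:nb}
Let $K\in\R$ and $N\in(1,\infty)$. Every infinitesimally Hilbertian $MCP(K,N)$-space is non-branching.
\end{theorem}

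Hilbertianity alone is not enough, even for smooth structures. All sub-Riemannian manifolds are infinitesimally Hilbertian \cite{LLP}, and Mietton and Rizzi \cite{MieRiz} found some that branch.

Our motivation comes from Poincar\'e inequalities. Rajala \cite{Rajala} proved that $CD(K,N)$-spaces satisfy a local $(1,1)$-Poincar\'e inequality whether or not they branch. Answering a question of Rajala, Eriksson-Bique \cite[Theorem 1.3]{EB} proved that $MCP(K,N)$-spaces satisfy a local $(1,p)$-Poincar\'e inequality for $p>N+1$. This makes Cheeger's differentiation theory \cite{Cheeger} available on them, and it is an ingredient of Li's recent rectifiability theorem \cite{Li}. Eriksson-Bique asked whether one can take $p=1$. For Hilbertian spaces the answer is yes.

To state the constants, we fix a scale $R>0$ and put
\begin{equation}\label{eq:n}
k:=\sqrt{(N-1)\max\{-K,0\}},\qquad n:=N+4kR.
\end{equation}
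If $K\geq0$, then $n=N$, and our estimates hold at all scales with the same constants.

\begin{theorem}\label{thm:pi}
Let $(X,d,\mu)$ be an infinitesimally Hilbertian $MCP(K,N)$-space. For every ball $B$ of radius $r\leq R$, every continuous $f\colon X\to\R$ and every upper gradient $g$ of $f$,
\[
\frac1{\mu(B)}\int_B|f-f_B|\dmu\leq 2^{2n+1}\,r\,\frac1{\mu(2B)}\int_{2B}g\dmu .
\]
\end{theorem}

We do not settle the question for spaces that are not Hilbertian. For those, a short direct argument lowers the exponent of \cite{EB} by two. This covers the range $p>N$ that was anticipated there.

\begin{proposition}\label{prop:general}
Every $MCP(K,N)$-space satisfies a local $(1,p)$-Poincar\'e inequality for each $p\geq1$ with $p>N-1$. The inequality is global if $K\geq0$.
\end{proposition}

\subsection{A four-point inequality}\label{subsec:four}

The \emph{excess} of a point $z$ between $x$ and $y$ is
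\[
\ex(x,z,y):=d(x,z)+d(z,y)-d(x,y).
\]
If two geodesics from $o$ to $y_1$ and $y_2$ branch at $z$, then both $\ex(o,z,y_1)$ and $\ex(o,z,y_2)$ vanish. Theorem \ref{thm:nb} is thus a limiting case of the following estimate, which is our main result.

\begin{theorem}\label{thm:four}
Let $(X,d,\mu)$ be an infinitesimally Hilbertian $MCP(K,N)$-space. Suppose that $o,z,y_1,y_2\in X$ satisfy
\[
d(o,z)\leq d(o,y_1)=d(o,y_2)=L\leq R.
\]
Then
\begin{equation}\label{eq:four}
d(o,z)\,d(y_1,y_2)\leq C\,L^{2-\alpha}\Big(\max_{i=1,2}\ex(o,z,y_i)\Big)^{\alpha},
\end{equation}
where $\alpha=(40n)^{-2}$ and $C$ depends only on $n$.
\end{theorem}

\remk We have not optimized $\alpha$, but the Euclidean value $1/2$ is not possible. In the Heisenberg group, with exponential coordinates, take $o=0$, $z=(\frac12,0,0)$ and $y_{1,2}=(1,0,\pm s)$. The distances $d(o,y_i)$ and $d(z,y_i)$ are smooth even functions of $s$ near $0$. So the excesses are $O(s^2)$, while $d(y_1,y_2)$ is a multiple of $|s|^{1/2}$. This forces $\alpha\leq1/4$.
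\medskip

We now outline the proof. The functions $e_i=\ex(o,\cdot,y_i)$ are non-negative, and their Laplacians are bounded above. This observation goes back to Abresch and Gromoll \cite{AbrGro}, and it is also basic in \cite{ColNab,Deng}. One would like to apply a Harnack inequality to $e_1$ and $e_2$. But that requires a $(1,2)$-Poincar\'e inequality, which is part of what we want to prove.

We work instead with a large negative power of
\[
E=\tfrac12(e_1+e_2)+\delta .
\]
This weight concentrates where \emph{both} excesses are small. We follow its mass along the gradient of $-d(y_1,\cdot)-d(y_2,\cdot)$. Because distance functions have gradients of length one, the rate at which mass is lost is controlled by an expression quadratic in the gradients of $e_1$ and $e_2$ (Lemma \ref{lem:transport}).

That expression is bounded by testing a Laplacian inequality with a negative power, as in Moser's work \cite{Moser}. We do this for two slightly different convex combinations of $e_1$ and $e_2$. They define comparable weights, and their two gradients determine those of $e_1$ and $e_2$ (Lemma \ref{lem:energy}). It follows that the mass near $z$ cannot disappear on the way to $y_1$ and $y_2$. For small $\delta$, this is possible only if $y_1$ and $y_2$ are close.

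The argument uses no heat flow and no second derivatives other than the Laplacian. In particular, it gives a short new proof of Deng's non-branching theorem.

\subsection{Applications}\label{subsec:appl}

The Abresch--Gromoll inequality bounds the excess from above near a geodesic. Theorem \ref{thm:four} gives a bound from below, provided that the geodesic can be extended. It also passes to limits.

\begin{corollary}\label{cor:stable}
Fix $K\in\R$ and $N\in(1,\infty)$.
\begin{enumerate}
\item Let $\gamma$ be a geodesic of length $\ell\in(0,R]$ in an infinitesimally Hilbertian $MCP(K,N)$-space, and let $t\in(0,1)$. If $\varepsilon:=\ex(\gamma_0,w,\gamma_t)\leq\ell$, then
\[
d\big(w,\gamma([0,t])\big)\leq\frac{C\ell}{1-t}\Big(\frac{\varepsilon}{\ell}\Big)^{\alpha},\qquad C=C(n).
\]
\item Every pointed Gromov--Hausdorff limit of infinitesimally Hilbertian $MCP(K,N)$-spaces is non-branching.
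\end{enumerate}
\end{corollary}

By Theorem \ref{thm:nb}, every result on essentially non-branching $MCP(K,N)$-spaces holds for all Hilbertian $MCP(K,N)$-spaces. The sharp spectral gap of Han and Milman \cite{HanMil} is one example. We record three more consequences of our theorems.

\begin{corollary}\label{cor:cons}
Let $(X,d,\mu)$ be an infinitesimally Hilbertian $MCP(K,N)$-space.
\begin{enumerate}
\item Let $\nu_0\ll\mu$ and $\nu_1$ be probability measures with finite second moments. The optimal plan from $\nu_0$ to $\nu_1$ for the cost $d^2$ is unique and is induced by a map.
\item If $(X,d,\mu')$ is any $MCP(K',N')$-space with the same metric, then $\mu$ and $\mu'$ are mutually absolutely continuous.
\item If $K\geq0$, then the heat equation on $X$ satisfies the scale-invariant parabolic Harnack inequality.
\end{enumerate}
\end{corollary}

These statements apply to every complete sub-Riemannian manifold that satisfies $MCP(K,N)$ for some measure of full support. No analyticity and no assumption on abnormal geodesics is needed.

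Borza and Rizzi \cite[Theorems 1.7 and 1.9]{BorRiz} proved the next result assuming the minimizing Sard property, whose validity is a well-known open problem. Theorem \ref{thm:nb} makes it unconditional. The terminology is that of \cite{BorRiz}.

\begin{corollary}\label{cor:carnot}
If a Carnot homogeneous space satisfies $MCP(K,N)$, then so does every Carnot homogeneous space to which it admits a quotient. In particular, a Carnot group that admits a quotient to the Martinet structure satisfies $MCP(K,N)$ for no $K$ and $N$.
\end{corollary}

\noindent\textbf{Open Question:} Does the $(1,1)$-Poincar\'e inequality hold in $MCP(K,N)$-spaces with $N\geq2$ that are not Hilbertian? Such spaces may branch, so a proof would need a substitute for Theorem \ref{thm:nb}.

\subsection{Structure of paper}

Section \ref{sec:prelim} contains the definitions and the comparison estimates. Theorems \ref{thm:four} and \ref{thm:nb} are proved in Section \ref{sec:four}, and the Poincar\'e inequalities in Section \ref{sec:pi}. These proofs use nothing from the literature beyond first order calculus on metric measure spaces and the monotonicity of $MCP(K,N)$ in $K$. The corollaries are proved in Section \ref{sec:cor}.

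\section{Notational conventions and preliminary results}\label{sec:prelim}

Throughout, $(X,d)$ is a complete separable metric space and $\mu$ is a Borel measure with $0<\mu(B)<\infty$ for every open ball $B=B(x,r)$. We write $\lambda B=B(x,\lambda r)$ and $d_x=d(x,\cdot)$. The mean of $f$ over $B$ is $f_B$, and
\[
\Lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)} .
\]

A \emph{geodesic} is a map $\gamma\colon[0,1]\to X$ with $d(\gamma_s,\gamma_t)=|s-t|\,\ell(\gamma)$, where $\ell(\gamma)=d(\gamma_0,\gamma_1)$. The space of geodesics with the uniform distance is $\Geo(X)$, and $\ev_t(\gamma):=\gamma_t$.

A Borel function $g\geq0$ is an \emph{upper gradient} of $f$ if $|f(x)-f(y)|\leq\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ with endpoints $x,y$. The space satisfies a \emph{local $(1,p)$-Poincar\'e inequality} if for every $R>0$ there is a $C$ such that
\[
\frac1{\mu(B)}\int_B|f-f_B|\dmu\leq Cr\Big(\frac1{\mu(2B)}\int_{2B}g^p\dmu\Big)^{1/p}
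\]
for all balls $B$ of radius $r\leq R$ and all continuous $f$ with upper gradient $g$. The inequality is \emph{global} if $C$ does not depend on $R$.

\begin{definition}[\cite{Ohta}]\label{def:mcp}
Let $K\leq0$ and $N\in(1,\infty)$, and let $k$ be as in \eqref{eq:n}. Put
\[
\beta_t(\ell):=t\left(\frac{\sinh(tk\ell/(N-1))}{\sinh(k\ell/(N-1))}\right)^{N-1},
\]
with $\beta_t(\ell):=t^N$ when $k\ell=0$. The space satisfies $MCP(K,N)$ if the following holds. For every $x\in X$ and every Borel set $Z$ with $0<\mu(Z)<\infty$ there is a Borel measure $\Pi$ on $\Geo(X)$, concentrated on geodesics starting at $x$, such that
\[
(\ev_1)_*\Pi=\mu|_Z\qquad\text{and}\qquad(\ev_t)_*\big(\beta_t(\ell)\,\Pi\big)\leq\mu\quad\text{for }0<t\leq1.
\]
\end{definition}

For $K>0$ the definition uses the sine in place of the hyperbolic sine. It implies $MCP(0,N)$ \cite{Ohta}, and this is all we use about that case. From now on $X$ is an $MCP(K,N)$-space, $R>0$ is arbitrary, and $n>1$ is given by \eqref{eq:n}.

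\begin{lemma}\label{lem:contract}
If $Z\subset B(x,4R)$, then the measure $\Pi$ in Definition \ref{def:mcp} satisfies
\begin{equation}\label{eq:contract}
(\ev_t)_*\Pi\leq t^{-n}\mu\qquad\text{and}\qquad(\ev_t)_*\Pi\leq e^{4kR}\,t^{-N}\mu .
\end{equation}
Moreover,
\begin{equation}\label{eq:bg}
\mu(B(x,tr))\geq t^n\mu(B(x,r))\qquad\text{for }0<t\leq1,\ 0<r\leq4R,
\end{equation}
and $X$ is proper and geodesic.
\end{lemma}

\begin{pf}
The function $e^{-\theta}\sinh(\theta)/\theta=(1-e^{-2\theta})/(2\theta)$ is decreasing. Hence $\beta_t(\ell)\geq t^Ne^{-(1-t)k\ell}$. Since $e^{-(1-t)}\geq t$, both bounds in \eqref{eq:contract} follow.

If $Z=B(x,r)$, then $(\ev_t)_*\Pi$ has mass $\mu(B(x,r))$ and is concentrated on $B(x,tr)$. This gives \eqref{eq:bg}. So $\mu$ is doubling up to every fixed scale, and the complete space $X$ is proper. Each point is joined by geodesics to a dense set of points. By the Arzel\`a--Ascoli theorem it is joined to all points.
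\end{pf}

We next recall the first order calculus of \cite{AGS1,AGS2,Gigli}. A \emph{test plan} is a finite Borel measure $\Pi$ on absolutely continuous curves $[0,1]\to X$ with $\int\!\int_0^1|\dot\gamma_t|^2\,dt\,d\Pi<\infty$ and $(\ev_t)_*\Pi\leq C\mu$ for some $C$ and all $t$. Every locally Lipschitz function $f$ has a minimal $2$-weak upper gradient $|Df|$. It depends only locally on $f$ and has the following properties.
\begin{itemize}
\item[(D1)] $|Df|\leq\Lip f$ almost everywhere.
\item[(D2)] For every test plan $\Pi$,
\[
\int|f(\gamma_1)-f(\gamma_0)|\,d\Pi\leq\int\!\!\int_0^1|Df|(\gamma_t)\,|\dot\gamma_t|\,dt\,d\Pi .
\]
\end{itemize}

\begin{definition}
The space $X$ is \emph{infinitesimally Hilbertian} if $W^{1,2}(X)$, with the norm $(\|f\|_2^2+\||Df|\|_2^2)^{1/2}$, is a Hilbert space.
\end{definition}

In that case we have one more property; see \cite[Section 4.3]{AGS2} or \cite[Section 4.3]{Gigli}.
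\begin{itemize}
\item[(D3)] The expression $\Gamma(f,g):=\frac14\big(|D(f+g)|^2-|D(f-g)|^2\big)$ is symmetric and bilinear. Almost everywhere, $\Gamma(f,f)=|Df|^2$, $|\Gamma(f,g)|\leq|Df||Dg|$, and
\[
\Gamma(f,gh)=g\,\Gamma(f,h)+h\,\Gamma(f,g),\qquad\Gamma(f,\Phi\circ g)=\Phi'(g)\,\Gamma(f,g)
\]
for $\Phi$ of class $C^1$.
\end{itemize}

The following Laplacian comparison estimate is due to Gigli \cite{Gigli}. We include a proof to make clear that it needs neither non-branching nor a Poincar\'e inequality.

\begin{lemma}\label{lem:laplace}
Suppose that $X$ is infinitesimally Hilbertian, and let $x\in X$. Then $|Dd_x|=1$ almost everywhere on $B(x,4R)\setminus\{x\}$. For every Lipschitz function $\varphi\geq0$ with compact support in that set,
\begin{equation}\label{eq:laplace}
-\int\Gamma(d_x,\varphi)\dmu\leq(n-1)\int\frac{\varphi}{d_x}\dmu .
\end{equation}
\end{lemma}

\begin{pf}
Let $\Pi$ be given by Definition \ref{def:mcp} for $x$ and $Z=B(x,4R)$. Its geodesics stay in $Z$. By \eqref{eq:contract}, restricting them to $[t,1]$ and reparametrizing gives a test plan for each $t\in(0,1)$. So for a locally Lipschitz $F$, property (D2) and Young's inequality give
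\begin{align*}
\int\frac{F(\gamma_1)-F(\gamma_t)}{1-t}\,d\Pi
&\leq\frac1{1-t}\int_t^1\!\!\int|DF|(\gamma_s)\,\ell(\gamma)\,d\Pi\,ds\\
&\leq\frac{t^{-n}}2\int_Z|DF|^2\dmu+\frac12\int_Zd_x^2\dmu .
\end{align*}
Take $F=g+\varepsilon\varphi$, where $g=d_x^2/2$ and $\varepsilon\geq0$. By \eqref{eq:contract} the left side is at least
\[
\frac{1+t}2\int_Zd_x^2\dmu+\varepsilon\,\frac{1-t^{-n}}{1-t}\int\varphi\dmu .
\]
Letting $t\to1$, we obtain
\begin{equation}\label{eq:variation}
\frac12\int_Zd_x^2\dmu-\varepsilon n\int\varphi\dmu\leq\frac12\int_Z|D(g+\varepsilon\varphi)|^2\dmu .
\end{equation}

We have $|Dg|=d_x|Dd_x|\leq d_x$. So the case $\varepsilon=0$ shows that $|Dd_x|=1$ almost everywhere on $Z\setminus\{x\}$. Now expand the square in \eqref{eq:variation}, divide by $\varepsilon$ and let $\varepsilon\to0$. This gives $-\int\Gamma(g,\varphi)\dmu\leq n\int\varphi\dmu$. Finally, replace $\varphi$ by $\varphi/d_x$ and use $\Gamma(g,\varphi/d_x)=\Gamma(d_x,\varphi)-\varphi/d_x$.
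\end{pf}

\section{Proving the four-point inequality}\label{sec:four}

In this section $X$ is infinitesimally Hilbertian, and $C$ denotes constants that depend only on $n$. Rescaling the metric changes neither $n$ nor the inequality \eqref{eq:four}. We therefore assume that $R\geq1$, and fix points with
\[
d(o,y_1)=d(o,y_2)=1,\qquad\tau:=\tfrac12d(y_1,y_2)\in(0,1].
\]
We also fix $\delta>0$, and define
\begin{gather*}
h:=d_o,\qquad u:=\tfrac12(d_{y_1}+d_{y_2}),\qquad v:=\tfrac12(d_{y_1}-d_{y_2}),\\
E:=h+u-1+\delta,\qquad\rho:=\min\{h,u\}.
\end{gather*}
The function $E$ is $2$-Lipschitz, and the other four are $1$-Lipschitz. The two excess functions $\ex(o,\cdot,y_i)$ are $E-\delta\pm v$. Thus the triangle inequality gives
\begin{equation}\label{eq:basic}
E\geq|v|+\delta\qquad\text{and}\qquad u\geq\tau .
\end{equation}

We will use the constants
\[
M:=2n,\qquad A:=1500\,n^3,\qquad\kappa:=A^{-2}.
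\]
All integrals below are taken over the region $\Omega$ or over its outer layer $S$, where
\[
\Omega:=\{E\leq\kappa\rho\},\qquad S:=\{\kappa\rho/2\leq E\leq\kappa\rho\}.
\]
The error terms will be measured by
\[
G:=|DE|^2+|Dv|^2 .
\]

\begin{lemma}\label{lem:region}
The set $\Omega$ is compact, and on it $\rho\geq\delta$ and $h+u\leq4/3$. If $\varphi\geq0$ is Lipschitz and vanishes outside $\Omega$, and if $|s|\leq1$, then
\begin{equation}\label{eq:tests}
-\int\Gamma(u,\varphi)\dmu\leq2n\int\frac\varphi\rho\dmu,\qquad
-\int\Gamma(E+sv,\varphi)\dmu\leq3n\int\frac\varphi\rho\dmu .
\end{equation}
Furthermore, almost everywhere on $\Omega$,
\begin{equation}\label{eq:algebra}
\Gamma(u,E)\geq-G/2,\qquad-\Gamma(u,h)\geq1-G,\qquad|Du|^2\geq1-G .
\end{equation}
\end{lemma}

\begin{pf}
On $\Omega$ we have $\delta\leq E\leq\rho/2$. Hence $h+u\leq1+\rho/2\leq1+(h+u)/4$, and so $h+u\leq4/3$. Also $|v|\leq\rho/2\leq u/2$ by \eqref{eq:basic}, which gives $\rho/2\leq d_{y_i}\leq2$. Therefore $\Omega$ is a compact subset of $B(x,4R)\setminus\{x\}$ for each $x\in\{o,y_1,y_2\}$. Lemma \ref{lem:laplace} now gives
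\[
-\int\Gamma(h,\varphi)\dmu\leq n\int\frac\varphi\rho\dmu,\qquad
-\int\Gamma(d_{y_i},\varphi)\dmu\leq2n\int\frac\varphi\rho\dmu .
\]
The functions $u$ and $u+sv$ are convex combinations of $d_{y_1}$ and $d_{y_2}$, and $E+sv$ differs from $h+(u+sv)$ by a constant. So \eqref{eq:tests} follows by bilinearity.

By the same lemma, $|Dh|=|D(u\pm v)|=1$ almost everywhere on $\Omega$. The parallelogram law gives $|Du|^2=1-|Dv|^2$. Since $h$ differs from $E-u$ by a constant, we also have $1=|DE|^2-2\Gamma(u,E)+|Du|^2$. Consequently
\[
\Gamma(u,E)=\tfrac12\big(|DE|^2-|Dv|^2\big),\qquad
\Gamma(u,h)=\Gamma(u,E)-|Du|^2=\tfrac12G-1 .
\]
These identities imply \eqref{eq:algebra}.
\end{pf}

We now define the test function. On $X\setminus\{o\}$ put
\[
\psi:=\Big(\frac hu\Big)^{A},\qquad
\chi:=\min\Big\{1,\Big(2-\frac{2E}{\kappa\rho}\Big)_+\Big\},\qquad
\varphi:=\chi^2\,\psi\,E^{-M},
\]
and let $\chi(o)=\varphi(o)=0$. The factor $\psi$ increases from $o$ towards $y_1$ and $y_2$. The cutoff $\chi$ vanishes outside $\Omega$ and equals $1$ where $E\leq\kappa\rho/2$.

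The functions $h$, $u$ and $E$ are bounded away from zero near the compact set $\Omega$. So $\chi$, $\chi\psi^{1/2}$ and $\varphi$ are Lipschitz, and the rules (D3) apply to all the products and powers below. By (D1), almost everywhere on $\Omega$,
\begin{equation}\label{eq:cutoff}
|D\psi|\leq\frac{2A\psi}\rho,\qquad
|D\chi|\leq\frac2\kappa\Big(\frac2\rho+\frac E{\rho^2}\Big)1_S\leq\frac6{\kappa\rho}\,1_S .
\end{equation}

We will compare the three finite integrals
\[
I:=\int_\Omega\frac\varphi\rho\dmu,\qquad
J:=\int_\Omega\frac{\varphi\,G}E\dmu,\qquad
T:=\int_S\psi\,\rho^{-M-1}\dmu .
\]
On $S$ the functions $E$ and $\rho$ are comparable, with constants depending only on $n$. So \eqref{eq:cutoff} gives
\begin{equation}\label{eq:errors}
\int_\Omega\psi\,E^{-M}|D\chi|\dmu+\int_\Omega\psi\,E^{1-M}|D\chi|^2\dmu\leq CT .
\end{equation}

\begin{lemma}\label{lem:transport}
We have $(A-2n)I\leq MJ+CT$.
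\end{lemma}

\begin{pf}
By the product and chain rules, almost everywhere on $\Omega$,
\[
-\Gamma(u,\varphi)=\varphi\left(-A\frac{\Gamma(u,h)}h+A\frac{|Du|^2}u+M\frac{\Gamma(u,E)}E\right)-2\chi\psi E^{-M}\Gamma(u,\chi).
\]
We have $1/\rho\leq1/h+1/u\leq2/\rho$. By \eqref{eq:algebra}, the bracket is therefore at least
\[
A(1-G)\Big(\frac1h+\frac1u\Big)-\frac{MG}{2E}
\geq\frac A\rho-\frac{2AG}\rho-\frac{MG}{2E}
\geq\frac A\rho-\frac{MG}E .
\]
In the last step we used $1/\rho\leq\kappa/E$ and $2A\kappa\leq M/2$. Integrating, and using $|Du|\leq1$ and \eqref{eq:errors}, we get
\[
-\int\Gamma(u,\varphi)\dmu\geq AI-MJ-CT .
\]
By \eqref{eq:tests}, the left side is at most $2nI$.
\end{pf}

The next estimate goes in the opposite direction. It matters that the coefficient of $I$ is smaller than $A-2n$.

\begin{lemma}\label{lem:energy}
We have $MJ\leq1440\,n^3I+CT$.
\end{lemma}

\begin{pf}
Put $s:=1/(2M+2)$, and let $F$ be either of the functions $F_\pm:=E\pm sv$. By \eqref{eq:basic},
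\[
1-s\leq F/E\leq1+s\leq(1-s)^{-1}.
\]
Bernoulli's inequality gives $(1-s)^{M+1}\geq1/2$. Hence
\begin{equation}\label{eq:comparable}
\tfrac12E^{j}\leq F^{j}\leq2E^{j}\qquad\text{for all real }j\text{ with }|j|\leq M+1 .
\end{equation}

Let $\zeta:=\chi\psi^{1/2}$, so that $\varphi=\zeta^2E^{-M}$. By (D3) and Young's inequality,
\begin{align*}
-\Gamma(F,\zeta^2F^{-M})&=M\zeta^2F^{-M-1}|DF|^2-2\zeta F^{-M}\Gamma(F,\zeta)\\
&\geq\frac M2\,\zeta^2F^{-M-1}|DF|^2-\frac2M\,F^{1-M}|D\zeta|^2 .
\end{align*}
Apply the second inequality of \eqref{eq:tests} with the test function $\zeta^2F^{-M}$. Then use \eqref{eq:comparable} to replace each power of $F$ by the same power of $E$. The result is
\begin{equation}\label{eq:cacc}
\frac M4\int_\Omega\frac{\varphi\,|DF|^2}E\dmu\leq6nI+\frac4M\int_\Omega E^{1-M}|D\zeta|^2\dmu .
\end{equation}

By \eqref{eq:cutoff},
\[
|D\zeta|^2\leq2\psi|D\chi|^2+\frac{2A^2\chi^2\psi}{\rho^2}.
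\]
On $\Omega$ we have $A^2E/\rho\leq1$. Together with \eqref{eq:errors}, this shows that the last integral in \eqref{eq:cacc} is at most $2I+CT$. Since $8/M\leq4n$, we obtain
\[
\frac M4\int_\Omega\frac{\varphi\,|DF_\pm|^2}E\dmu\leq10nI+CT .
\]

Add these two inequalities, and note that
\[
|DF_+|^2+|DF_-|^2=2|DE|^2+2s^2|Dv|^2\geq2s^2G .
\]
This gives $MJ\leq40ns^{-2}I+CT$. Finally, $s^{-1}=4n+2\leq6n$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:four}]
We may assume that $z\neq o$ and $y_1\neq y_2$, and we rescale so that $L=1$. Let $\eta:=d(o,z)\in(0,1]$, and let $\delta$ be any number larger than both excesses $\ex(o,z,y_i)$. It suffices to prove that
\begin{equation}\label{eq:goal}
\eta\tau\leq C\delta^\alpha .
\end{equation}
If $\delta\geq\kappa\eta\tau/16$, this follows from $\eta\tau\leq(\eta\tau)^\alpha$. So assume that $\delta<\kappa\eta\tau/16$.

We have $A-2n-1440n^3\geq1$, and $I$ is finite. Thus Lemmas \ref{lem:transport} and \ref{lem:energy} give
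\begin{equation}\label{eq:IT}
I\leq CT .
\end{equation}
It remains to estimate the two sides.

\medskip\noindent\textbf{Lower bound for $I$:} Since $E(z)\leq2\delta$, we have $E\leq4\delta$ on $B(z,\delta)$. On that ball $h\geq\eta/2$ and $u\geq\tau$, so $\rho\geq\eta\tau/2$ and $E\leq\kappa\rho/2$. Hence $B(z,\delta)\subset\Omega$ and $\chi=1$ on $B(z,\delta)$. By Lemma \ref{lem:region} we also have $\rho\leq1$ and $h/u\geq\eta/3$ there. Using \eqref{eq:bg} and $M=2n$, we find
\[
I\geq\Big(\frac\eta3\Big)^A(4\delta)^{-M}\mu(B(z,\delta))\geq C^{-1}\eta^A\,\delta^{-n}\,\mu(B(z,3)).
\]

\noindent\textbf{Upper bound for $T$:} On $\Omega$ we have $\rho\geq hu/(h+u)\geq hu/2$. Since $A\geq M+1$, it follows that
\[
\psi\,\rho^{-M-1}\leq2^{M+1}h^{A-M-1}u^{-A-M-1}\leq2^A\tau^{-A-M-1}.
\]
Also $\Omega\subset B(z,3)$, because $h\leq4/3$ on $\Omega$. Thus
\[
T\leq2^A\tau^{-A-M-1}\mu(B(z,3)).
\]

Inserting both bounds into \eqref{eq:IT}, we obtain
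\[
(\eta\tau)^{A+M+1}\leq\eta^A\tau^{A+M+1}\leq C\delta^n .
\]
Since $\delta<1$ and $n/(A+M+1)\geq1/(1503n^2)\geq\alpha$, this proves \eqref{eq:goal}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:nb}]
Suppose that two geodesics $\gamma$ and $\sigma$ agree on $[0,t]$, where $t>0$. They have the same length $\ell$, and we may assume that $\ell>0$. For $s\in[t,1]$, apply Theorem \ref{thm:four} with $R=\ell$, $o=\gamma_0$, $z=\gamma_t$, $y_1=\gamma_s$ and $y_2=\sigma_s$. Both excesses vanish and $d(o,z)>0$. Hence $\gamma_s=\sigma_s$.
\end{pf}

\section{Proving the Poincar\'e inequalities}\label{sec:pi}

The bound \eqref{eq:contract} degenerates as $t\to0$. If geodesics are unique, then contracting to $x$ and contracting to $y$ use the same geodesic from $x$ to $y$, and each contraction controls one half of it. This is the argument behind the segment inequality of Cheeger and Colding \cite{CheCol}. Von Renesse \cite{Renesse} used it for measure contraction. We give the details for completeness.

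Let $U\subset X\times X$ be the set of pairs that are joined by exactly one geodesic, and denote that geodesic by $\gamma^{xy}$. By the Arzel\`a--Ascoli theorem, the pairs joined by two geodesics at distance at least $1/j$ from each other form a closed set. So $U$ is Borel. For the same reason, $(x,y)\mapsto\gamma^{xy}$ is continuous on $U$. Note that $U$ is symmetric and $\gamma^{xy}_t=\gamma^{yx}_{1-t}$.

\begin{lemma}\label{lem:unique}
Let $X$ be a non-branching $MCP(K,N)$-space and let $x\in X$. Then $(x,y)\in U$ for almost every $y$. For Borel sets $Z\subset B(x,4R)$, Borel functions $g\geq0$ and $0<t\leq1$,
\begin{equation}\label{eq:segment}
\int_Zg(\gamma^{xy}_t)\dmu(y)\leq t^{-n}\int g\dmu .
\end{equation}
\end{lemma}

\begin{pf}
For $0<t<1$ consider the compact set
\[
Z_t:=\{\gamma_t:\gamma\in\Geo(X),\ \gamma_0=x,\ \ell(\gamma)\leq R\}\subset B(x,R).
\]
By \eqref{eq:contract}, $\mu(Z_t)\geq t^n\mu(B(x,R))$. So almost every $y\in B(x,R)$ has the form $y=\gamma_t$ with $\gamma_0=x$ and $t<1$.

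Take two geodesics from $x$ to such a $y$, and continue both by $\gamma|_{[t,1]}$. This gives two geodesics that agree on $[t,1]$. Since their reversals do not branch, they are equal. As $R$ is arbitrary, the first claim follows.

Consequently the measure $\Pi$ of Definition \ref{def:mcp} is the image of $\mu|_Z$ under $y\mapsto\gamma^{xy}$, and \eqref{eq:segment} follows from \eqref{eq:contract}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:pi}]
Lemma \ref{lem:unique} applies, by Theorem \ref{thm:nb}. A geodesic between points of $B$ has length less than $2r$ and lies in $2B$. Put $\tilde g=g1_{2B}$. For almost every $(x,y)\in B\times B$,
\[
|f(x)-f(y)|\leq2r\int_{1/2}^1\big(\tilde g(\gamma^{xy}_t)+\tilde g(\gamma^{yx}_t)\big)\,dt .
\]
Integrate over $B\times B$. Apply \eqref{eq:segment} in the variable $y$ to the first term, and in the variable $x$ to the second. We get
\[
\int_B|f-f_B|\dmu\leq\frac1{\mu(B)}\int_B\int_B|f(x)-f(y)|\dmu(y)\dmu(x)\leq2^{n+1}r\int_{2B}g\dmu .
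\]
The theorem follows, since $\mu(2B)\leq2^n\mu(B)$ by \eqref{eq:bg}.
\end{pf}

When geodesics may branch, we contract all the way to $x$. Averaging over $x$ then recovers one power of $t$.

\begin{pf}[Proof of Proposition \ref{prop:general}]
Let $B$ be a ball of radius $r\leq R$. We may assume that $0<r\leq2\diam X$, since larger balls are equal to $X$. Here $C$ denotes constants that depend only on $N$, $kR$ and $p$.

We first claim that
\begin{equation}\label{eq:linear}
\mu(B(w,s)\cap B)\leq C\,\frac sr\,\mu(B)\qquad\text{for }w\in2B,\ s>0 .
\end{equation}
Put $a=r/5$. The claim is clear if $s\geq a$, so let $s<a$. Since $X$ is connected and $a<\frac12\diam X$, there is a point $y$ with $d(w,y)=a$. Then $B(w,s)\subset B(y,a+s)\setminus B(y,a-s)$ and $B(y,a+s)\subset3B$. By \eqref{eq:bg},
\[
\mu(B(w,s))\leq\Big(1-\Big(\frac{a-s}{a+s}\Big)^n\Big)\mu(3B)\leq\frac{2ns}a\,3^n\mu(B).
\]
This proves \eqref{eq:linear}.

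Now fix $x\in B$, and let $\Pi$ be given by Definition \ref{def:mcp} for $x$ and $Z=B$. The measure $(\ev_t)_*\Pi$ has mass $\mu(B)$ and is concentrated on $2B\cap B(x,2tr)$. By H\"older's inequality and the second bound in \eqref{eq:contract},
\begin{align*}
|f(x)-f_B|&\leq\frac{2r}{\mu(B)}\int_0^1\!\!\int g(\gamma_t)\,d\Pi\,dt\\
&\leq Cr\int_0^1\Big(\frac{t^{-N}}{\mu(B)}\int_{2B\cap B(x,2tr)}g^p\dmu\Big)^{1/p}dt .
\end{align*}
Average over $x\in B$. Jensen's inequality, Fubini's theorem and \eqref{eq:linear} give
\begin{align*}
\frac1{\mu(B)}\int_B|f-f_B|\dmu
&\leq Cr\int_0^1\Big(\frac{t^{-N}}{\mu(B)^2}\int_{2B}g(w)^p\,\mu(B(w,2tr)\cap B)\dmu(w)\Big)^{1/p}dt\\
&\leq Cr\Big(\frac1{\mu(2B)}\int_{2B}g^p\dmu\Big)^{1/p}\int_0^1t^{(1-N)/p}\,dt .
\end{align*}
The last integral is finite for $p>N-1$.
\end{pf}

\remk The Hilbertian hypothesis can be stated in terms of differentiability. By Proposition \ref{prop:general} or \cite{EB}, every $MCP(K,N)$-space carries Cheeger's cotangent bundle, normed so that $|df|=\Lip f$ almost everywhere \cite{Cheeger}. If these norms come from inner products, then (D1)--(D3) hold with $\Lip f$ in place of $|Df|$. Our proofs use only these three properties, so Theorems \ref{thm:nb}, \ref{thm:pi} and \ref{thm:four} hold under this assumption as well.

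\section{Corollaries and applications}\label{sec:cor}

\begin{pf}[Proof of Corollary \ref{cor:stable}]
(1) Put $o=\gamma_1$, $z=\gamma_t$ and $L=d(o,w)$. Since $L\geq\ell-d(\gamma_0,w)$,
\[
\ex(o,z,w)=(1-t)\ell+d(z,w)-L\leq\varepsilon .
\]
If $L<(1-t)\ell$, this gives $d(z,w)\leq\varepsilon$. If $L>\ell$, then $d(z,w)>t\ell$, and so $d(\gamma_0,w)\leq\varepsilon$. In both cases we are done, because $\varepsilon\leq\ell(\varepsilon/\ell)^\alpha$.

Otherwise there is a point $y\in\gamma([0,t])$ with $d(o,y)=L$, and $\ex(o,z,y)=0$. Theorem \ref{thm:four} then gives $(1-t)\ell\,d(w,y)\leq C\ell^{2-\alpha}\varepsilon^\alpha$.

(2) Suppose that the limit branches. Then it contains points $o$, $z$ and $y_1\neq y_2$ with $0<d(o,z)<d(o,y_1)=d(o,y_2)=L$ and $\ex(o,z,y_i)=0$. Choose points $o^j,z^j,y_1^j,y_2^j$ in the approximating spaces that converge to them. We can arrange that $d(o^j,y_1^j)=d(o^j,y_2^j)$ by moving the farther point along a geodesic towards $o^j$, through a distance that tends to zero. Now \eqref{eq:four} with $R=2L$ gives a contradiction for large $j$.
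\end{pf}

\begin{pf}[Proof of Corollary \ref{cor:cons}]
(1) Cavalletti and Mondino \cite[Theorem 1.1]{CavMon} proved this statement for all essentially non-branching $MCP(K,N)$-spaces. Their theorem applies by Theorem \ref{thm:nb}.

(2) Non-branching is a property of the metric, so Lemma \ref{lem:unique} holds for both measures. The claim is then a case of Kell's rigidity theorem \cite{Kell}. We recall the argument.

Suppose that a compact set $Z$ has $\mu(Z)=0<\mu'(Z)$. Take a ball $B\supset Z$, and an exponent $n$ for which \eqref{eq:segment} holds for both measures whenever the point and the set lie in $B$. For $x\in B$ and $y\in Z$, the point $\gamma^{xy}_t$ lies in the closed $(1-t)\diam B$-neighborhood $Z^t$ of $Z$. Fix $t<1$ with $t^{-n}\mu'(Z^t\setminus Z)<\mu'(Z)$, and put
\[
W:=\{(x,y)\in(B\times Z)\cap U:\gamma^{xy}_t\in Z\}.
\]
By \eqref{eq:segment} for $\mu'$, the section of $W$ at each $x\in B$ has positive $\mu'$-measure. By \eqref{eq:segment} for $\mu$, the section at each $y\in Z$ has $\mu$-measure at most $(1-t)^{-n}\mu(Z)=0$. This contradicts Fubini's theorem. So $\mu'\ll\mu$, and the same argument gives $\mu\ll\mu'$.

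(3) The energy $\int|Df|^2\dmu$ is a strongly local regular Dirichlet form \cite[Section 4.3]{AGS2}. Its intrinsic distance is $d$. Indeed, $|Dd_x|\leq1$. Conversely, let $f$ be a continuous function, locally in $W^{1,2}$, with $|Df|\leq1$. Apply (D2), which holds for such functions, to the contraction of a small ball around $y$ to $x$, restricted to $[t,1]$. Letting $t$ and the radius tend to zero gives $|f(x)-f(y)|\leq d(x,y)$.

For $K\geq0$ the measure is doubling by \eqref{eq:bg}, and Theorem \ref{thm:pi} holds at all scales. These two properties imply the scale-invariant $(2,2)$-Poincar\'e inequality for $W^{1,2}$-functions \cite[Theorem 5.1]{HajKos}. By Sturm's theorem \cite{SturmIII}, doubling and this inequality imply the parabolic Harnack inequality.
\end{pf}

For the last corollary we use the following results of Borza and Rizzi \cite[Section 1, in particular Theorems 1.1 and 1.4--1.6]{BorRiz}. They involve a local version $MCP_{\rm loc}(K,N)$ of the measure contraction property. They also involve a condition called $\delta$-essentially non-branching, which holds in every non-branching space.
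\begin{itemize}
\item[(a)] Both $MCP_{\rm loc}(K,N)$ and the $\delta$-essentially non-branching condition pass to quotients by discrete groups of metric measure isometries that act freely and properly.
\item[(b)] If a $\delta$-essentially non-branching space satisfies $MCP_{\rm loc}(K,N)$, then so does its quotient by a torus of metric measure isometries that acts freely.
\item[(c)] A quotient between Carnot homogeneous spaces factors as $\mathbb M_0\to\dots\to\mathbb M_s$. Each $\mathbb M_i$ is a Carnot homogeneous space, and each arrow is a quotient as in (a) followed by a quotient as in (b).
\item[(d)] For Carnot homogeneous spaces, $MCP_{\rm loc}(K,N)$ is equivalent to $MCP(K,N)$.
\item[(e)] The Martinet structure satisfies $MCP(K,N)$ for no $K$ and $N$.
\end{itemize}

\begin{pf}[Proof of Corollary \ref{cor:carnot}]
Factor the quotient as in (c), and suppose that $\mathbb M_i$ satisfies $MCP(K,N)$. It is a sub-Riemannian manifold, so it is infinitesimally Hilbertian \cite{LLP}. By Theorem \ref{thm:nb} it is non-branching. Then (a), (b) and (d) show that $\mathbb M_{i+1}$ satisfies $MCP(K,N)$. The first statement follows by induction, and the second follows from (e).
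\end{pf}

\end{document}
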